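\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\trdeg}{\operatorname{trdeg}}

\title{Irreducibility of All Non-Classical Heavy Tops via a Maximal Galois Groupoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the \textbf{Galois groupoid} of every non-classical heavy top, for an arbitrary inertia tensor, centre of mass and area constant. Outside the cases of Euler, Lagrange, Kovalevskaya and Goryachev--Chaplygin, it consists of all symplectic germs that preserve the energy. Hence the classical list remains complete under much weaker notions of integrability. For any other top, an additional first integral, even a local or multivalued one, satisfies no algebraic differential equation except those shared by all first integrals. Moreover, almost every motion is \textbf{irreducible}: it cannot be obtained from linear differential equations, abelian functions and algebraic differential equations of order at most two. The proof exhibits, by closed formulas, infinitely many resonances at high energy. They give rise to a Zariski dense set of closed orbits with nonzero twist.
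\end{abstract}

\section{Introduction}

A heavy rigid body turning about a fixed point is known to be integrable in the cases of Euler, Lagrange and Kovalevskaya, and, when the area constant vanishes, in that of Goryachev and Chaplygin \cite{BM}. Mityushov \cite{Mit} recently proposed to characterise these cases, for a centre of mass on a principal axis, by a degeneracy of the field \(I^{-1}(I\Omega\times\Omega)\). That criterion needs correction, because the position of the centre of mass matters (see Section~6). The question behind it is the subject of this paper: what geometric property separates the classical tops from all others?

The established answers concern first integrals. Husson \cite{Husson} excluded additional algebraic integrals. Poincar\'e's small parameter method was applied to the top by Kozlov \cite{Kozlov96,Kozlov24}, and the symmetric top was studied by Kozlov and Treshchev \cite{KT85} and by Polekhin \cite{Polekhin}. The strongest results are Ziglin's \cite{Z80,Z83,Z97,Z24}: outside the classical cases the Euler--Poisson equations have no additional meromorphic or real-analytic integral. Maciejewski and Przybylska \cite{MP} reproved the symmetric case by differential Galois theory.

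These theorems concern integrals with one value, or finitely many. They leave open whether some other top has a multivalued integral given by quadratures, or can be solved by linear equations or Painlev\'e transcendents. Such questions are governed by the \textbf{Galois groupoid} of Malgrange \cite{Malgrange}, the pseudogroup preserving all rational differential invariants of the flow. It has been computed for Painlev\'e equations by Casale \cite{Casale}, Cantat and Loray \cite{CL}, and Casale and Weil \cite{CW}. The related property of minimality is known for generic polynomial vector fields by work of Jaoui \cite{Jaoui}. We know of no such result for the heavy top.

Our main result is that the Galois groupoid of \emph{every} non-classical top is \textbf{maximal} on \emph{every} level of the area integral. Thus a top either has one of the classical polynomial integrals, or has no algebraic invariant of any differential order beyond those coming from its energy and symplectic form.

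Several ideas in the proof are borrowed. Obstructing integrals by periodic orbits born from resonances is Poincar\'e's method. The infinitude of first-order resonances of the triaxial top is due to Kozlov (see \cite{Kozlov96}); we prove the form that we need. Looking for higher-order resonances along an edge of the Fourier polygon is the method of Kozlov and Treshchev \cite{KT88}. Proving maximality by excluding invariant foliations and affine structures follows \cite{Casale,CL,CW}. What we add is a criterion based on twist orbits, which needs no algebraic particular solution and also controls the time and energy directions, and closed formulas for the resonances of all non-classical symmetric tops.

Section~2 fixes the definitions. Section~3 states the main theorem and derives it from the density of twist orbits. Section~4 computes the resonances, and Section~5 proves the density. Section~6 gives the resulting map of integrable cases and an application to tensor invariants. Section~7 discusses what remains open.

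\section{The Euler--Poisson Field and Its Invariant Structures}

Let \(I=\operatorname{diag}(I_1,I_2,I_3)\) with \(I_j>0\), let \(r\in\R^3\) be the centre-of-mass vector, and let \(c\in\R\). The equations
\begin{equation}\label{EP}
\dot M=M\times\Omega+\Gamma\times r,\qquad \dot\Gamma=\Gamma\times\Omega,\qquad \Omega=I^{-1}M,
\end{equation}
define a vector field \(X\) on the smooth irreducible fourfold
\[
\cO_c=\{(M,\Gamma)\in\C^6:\ \Gamma\cdot\Gamma=1,\ M\cdot\Gamma=c\}.
\]
It is Hamiltonian for the Lie--Poisson symplectic form \(\sigma\), with \(H=H_0+r\cdot\Gamma\) and \(H_0=\frac12M\cdot\Omega\).

\begin{definition}[Classical cases]
The triple \((I,r,c)\) is \textbf{classical} if, for some choice of principal axes, one of the following holds:
\begin{itemize}
\item Euler: \(r=0\);
\item Lagrange: \(I_1=I_2\) and \(r_1=r_2=0\) (this includes every spherical top);
\item Kovalevskaya: \(I_1=I_2=2I_3\) and \(r_3=0\);
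\item Goryachev--Chaplygin: \(I_1=I_2=4I_3\), \(r_3=0\) and \(c=0\).
\end{itemize}
\end{definition}

Near a point \(p\) with \(dH(p)\ne0\), Darboux's theorem gives \textbf{adapted charts} \((t,h,x,y)\), centred at \(p\), in which
\[
h=H-H(p),\qquad \sigma=dt\wedge dh+dx\wedge dy,\qquad X=\partial_t .
\]
Any local first integral \(F\) with \(F(p)=0\) and \((dF\wedge dH)(p)\ne0\) can serve as \(x\). The functions \((h,x,y)\) are coordinates on the local space of orbits.

Let \(S_k\) be the group of \(k\)-jets of changes of adapted chart. It is the semidirect product of \(SL_2(\C)\) and a unipotent group, so it is connected. Its Lie algebra consists of the Hamiltonian fields of the polynomials in
\begin{equation}\label{sk}
\mathfrak s_k=\bigoplus_{2\le j+d\le k+1}E_{j,d},\qquad E_{j,d}=h^j\cdot\{\text{forms of degree \(d\) in \(x,y\)}\}.
\end{equation}
A \(k\)-jet of a chart is the jet of an adapted chart exactly when the formula for \(h\) holds to order \(k\) and that for \(\sigma\) to order \(k-1\). This follows by induction on the degree, since the lowest nonlinear discrepancy from an adapted chart is a Hamiltonian field whose Hamiltonian does not involve \(t\). These jets therefore form an algebraic principal \(S_k\)-bundle \(\mathcal P_k\) over \(\{dH\neq0\}\).

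Bundles of tensors, of jets of functions and of jets of submanifolds are associated with \(\mathcal P_k\). The flow of \(X\) lifts to every associated bundle. The fibre over \(p\) is acted on by the group \(S_{k,p}\cong S_k\) of \(k\)-jets of symplectic germs that fix \(p\) and preserve \(H\).

\begin{definition}[Maximality]
An \textbf{invariant structure} is a Zariski closed subset \(Z\) of a bundle associated with some \(\mathcal P_k\), invariant under the lifted flow. The field \(X\) is \textbf{maximal} if
\begin{itemize}
\item[(M1)] every rational first integral on \(\cO_c\) belongs to \(\C(H)\);
\item[(M2)] for every invariant structure \(Z\), the fibre \(Z_p\) is \(S_{k,p}\)-invariant for all \(p\) in a nonempty Zariski open set.
\end{itemize}
\end{definition}

The Galois groupoid consists of the germs that preserve all rational first integrals of the lifts of \(X\) to the frame bundles \cite{Malgrange,CD}. Applying (M2) to graphs, and then (M1), shows that for maximal \(X\) every rational first integral on \(\mathcal P_k\) lies in \(\C(H)\). Every frame is an adapted frame composed with a fixed jet. So the Galois groupoid of a maximal field is
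\[
\{\varphi:\ \varphi^*\sigma=\sigma,\ H\circ\varphi=H\}.
\]

\begin{definition}[Special integrals]
A local holomorphic first integral \(F\) with \(dF\wedge dH\not\equiv0\) is \textbf{special} if it satisfies an algebraic partial differential equation on \(\cO_c\) that is not satisfied by all local first integrals. Equivalently, for some \(k\) its \(k\)-jets are not Zariski dense in the bundle \(\mathcal J_k\) of \(k\)-jets of local first integrals.
\end{definition}

Since \(\dim\mathcal J_k\to\infty\), an additional integral is special whenever it and its derivatives generate a field of finite transcendence degree. This covers algebraic, elementary and Liouvillian integrals, and integrals built from abelian functions and solutions of linear ordinary differential equations. No single-valuedness is required.

Let \(\Bbbk\subset\C\) be the algebraic closure of \(\mathbb Q(I_1,I_2,I_3,r_1,r_2,r_3,c)\).

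\begin{definition}[Reducible motions]
A solution \(\xi(t)\) of \eqref{EP} on \(\cO_c\) is \textbf{generic} if \(\xi(0)\) lies on no proper subvariety defined over \(\Bbbk\). It is \textbf{reducible} if its components lie in the last field of a tower of differential fields \(\C=\cL_0\subset\dots\subset\cL_s\) in which every step has transcendence degree at most \(2\) or is strongly normal in the sense of Kolchin \cite{Kolchin}.
\end{definition}

As \(\Bbbk\) is countable, almost every real motion is generic. Strongly normal extensions include those obtained from linear equations of any order and from abelian functions. The definition thus allows all the operations of Painlev\'e, Nishioka and Umemura (see \cite{CW}), and also arbitrary algebraic equations of second order.

Finally, a \emph{closed orbit} is a loop in a non-stationary complex phase curve. Continuing the flow along the loop from one of its points \(p\) gives the \emph{period map} \(\varphi\), a symplectic germ that fixes \(p\) and preserves \(H\). It induces area-preserving return maps \(\varphi_h(x,y)\). If the multipliers \(\Lambda^{\pm1}\) of \(\varphi_0\) are not roots of unity, then in suitable coordinates
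\begin{equation}\label{BNF}
\varphi_0(x,y)=\bigl(\Lambda x(1+bxy),\ \Lambda^{-1}y(1-bxy)\bigr)+O(4),
\end{equation}
and the fixed point persists for small \(h\), with multiplier \(\Lambda(h)\).

\begin{definition}[Twist orbits]
A closed orbit is a \textbf{twist orbit} if \(\Lambda\) is not a root of unity, \(b\ne0\) and \(\Lambda'(0)\ne0\).
\end{definition}

\section{Galois Maximality and Liouville Integrability: Main Theorem}

\begin{theorem}[Classical or Maximal]\label{main}
For any \((I,r,c)\) the following are equivalent:
\begin{enumerate}
\item[(i)] \((I,r,c)\) is classical;
\item[(ii)] \(X\) has a polynomial first integral on \(\cO_c\) independent of \(H\);
\item[(iii)] \(X\) has a special integral;
\item[(iv)] some generic motion is reducible;
\item[(v)] \(X\) is not maximal.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication (i)\(\Rightarrow\)(ii) is classical \cite{BM}, and (ii) gives (iii) and (v) at once. The classical integrals are defined over \(\Bbbk\). Under (i) a generic motion therefore lies on an algebraic surface and generates a differential field of transcendence degree at most \(2\). This gives (iv).

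Suppose that (i) fails. Theorem~\ref{dense} below shows that twist orbits are Zariski dense in \(\cO_c\). By Proposition~\ref{criterion}, \(X\) is maximal, so (ii) and (v) fail. By Propositions~\ref{special} and~\ref{minimal}, (iii) and (iv) fail as well.
\end{proof}

The three propositions occupy the rest of this section. We begin with a local fact.

\begin{lemma}\label{local}
Near a point \(p\) of a twist orbit, the period map preserves none of the following holomorphic objects:
\begin{enumerate}
\item[(a)] a function \(F(h,x,y)\) with \((dF\wedge dh)(p)\ne0\);
\item[(b)] a line field on the \((x,y)\)-plane \(h=0\);
\item[(c)] an affine connection on that plane;
\item[(d)] a vector field \(Y\) on \((h,x,y)\)-space with \(Yh=1\).
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The number \(1\) is not a multiplier.

(b) At the origin the line is an eigenline. Exchanging \(x\) and \(y\) if necessary, write the field as \(dy=\ell(x,y)\,dx\) with \(\ell(0)=0\). By \eqref{BNF}, invariance gives
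\[
\Lambda\,\ell(\Lambda x,\Lambda^{-1}y)=\Lambda^{-1}\ell(x,y)-\Lambda^{-1}by^2+O(3).
\]
The coefficient of \(y^2\) gives \(b=0\), a contradiction.

(c) The exponential map would linearise \(\varphi_0\). A linear map preserves a constant line field, contradicting (b).

(d) The flow of \(Y\) would conjugate \(\varphi_0\) to \(\varphi_h\), so \(\Lambda(h)\) would be constant.
\end{proof}

\begin{proposition}[Twist criterion]\label{criterion}
If the union of the twist orbits is Zariski dense in \(\cO_c\), then \(X\) is maximal.
\end{proposition}

\begin{proof}
Let \(F\) be a rational first integral. By Lemma~\ref{local}(a) and density, \(dF\wedge dH=0\). A generic level of \(H\) is irreducible, because its projection to the sphere \(\Gamma\cdot\Gamma=1\) has fibres of dimension at most one and a smooth conic as generic fibre. Hence \(F\in\C(H)\), which is (M1).

Let \(Z\) be an invariant structure; we may take \(k\ge2\). The stabilisers of the fibres \(Z_p\) in \(S_{k,p}\) form a constructible family of algebraic groups. Over a nonempty Zariski open set \(\mathcal U\), their Lie algebras \(\mathfrak g_p\) therefore form an algebraic vector bundle. It is preserved by the flow, and so by period maps. We shall shrink \(\mathcal U\) several times; by density it always meets a twist orbit. As \(S_k\) is connected, it suffices to prove that \(\mathfrak g_p=\mathfrak s_k\) in an adapted chart.

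\emph{Step 1: \(\mathfrak g_p\) maps onto \(E_{0,2}=\mathfrak{sl}_2\).} Shrink \(\mathcal U\) so that the image has constant dimension. At a point of a twist orbit the stabiliser contains the jet of the period map, whose image in \(SL_2\) has infinite order. So the dimension is not zero.

A subalgebra of \(\mathfrak{sl}_2\) of dimension one or two has exactly one or two invariant lines. If this case occurs, then after shrinking \(\mathcal U\) these lines locally form one or two holomorphic line fields. They are invariant under the flow, so they descend to the local orbit space of each energy level. At a twist orbit the square of the period map preserves each of them. A twist orbit traversed twice is a twist orbit, so this contradicts Lemma~\ref{local}(b).

\emph{Step 2: two affine actions.} Let \(A_p\) be the space of values at \(p\) of torsion-free connections on the \((x,y)\)-plane for which \(dx\wedge dy\) is parallel. Their Christoffel symbols, with the upper index lowered, are totally symmetric. Hence \(A_p\) is an affine space over \(E_{0,3}\), and \(\mathfrak s_k\) acts on it through the quotient \(\mathfrak{sl}_2\ltimes E_{0,3}\), the cubic Hamiltonians acting by translations.

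Let \(B_p\) be the space of tangent vectors \(Y\) to \((h,x,y)\)-space at \(p\) with \(Yh=1\). In the same way \(\mathfrak s_k\) acts on \(B_p\) through \(\mathfrak{sl}_2\ltimes E_{1,1}\), with \(E_{1,1}\) acting by translations.

Let \(E\) be \(E_{0,3}\) or \(E_{1,1}\). It is a nontrivial irreducible \(\mathfrak{sl}_2\)-module. By Step~1, the image of \(\mathfrak g_p\) in \(\mathfrak{sl}_2\ltimes E\) is either everything or isomorphic to \(\mathfrak{sl}_2\). Suppose the latter holds for generic \(p\). The image then has a fixed point in the affine space, by Whitehead's lemma. This point is unique, since \(E\) has no nonzero invariant vector. It therefore depends rationally on \(p\) and is invariant under the flow. This contradicts Lemma~\ref{local}(c) or (d). So both images are full.

\emph{Step 3: generation.} Let \(\mathfrak u\) be the nilpotent ideal of \(\mathfrak s_k\) formed by all summands of \eqref{sk} except \(E_{0,2}\). The image of \(\mathfrak g_p\cap\mathfrak u\) in \(E_{0,3}\oplus E_{1,1}\) is an \(\mathfrak{sl}_2\)-submodule, and it maps onto both summands by Step~2. The summands are not isomorphic, so the image is their sum.

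For \(d,d'\ge1\), the brackets \(\{E_{j,d},E_{j',d'}\}\) span the irreducible module \(E_{j+j',d+d'-2}\). Repeated brackets with \(E_{0,3}\) thus produce all \(E_{0,d}\) with \(d\ge4\). Brackets with \(E_{1,1}\) then produce all \(E_{j,d}\) with \(j\ge1\) and \(j+d\ge3\), and \(\{hx,hy\}=h^2\). Hence \(\mathfrak u/[\mathfrak u,\mathfrak u]=E_{0,3}\oplus E_{1,1}\). A subalgebra of a nilpotent Lie algebra that maps onto its abelianisation is the whole algebra. So \(\mathfrak g_p\supset\mathfrak u\), and Step~1 gives \(\mathfrak g_p=\mathfrak s_k\).
\end{proof}

\begin{proposition}[No special integrals]\label{special}
If \(X\) is maximal, it has no special integral.
\end{proposition}

\begin{proof}
Let \(F\) be a local first integral with \(dF\wedge dH\not\equiv0\). The Zariski closure \(Z\subset\mathcal J_k\) of its \(k\)-jets is an invariant structure. The group \(S_{k,p}\) is transitive on the jets of first integrals with a given value and with differential independent of \(dH\), since each of them, minus its value, is the coordinate \(x\) of an adapted chart. By (M2), for generic \(p\) in the domain of \(F\), the set \(Z\) contains all jets at \(p\) with value \(F(p)\).

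If \(Z\ne\mathcal J_k\), expand a nontrivial equation of \(Z\) in the derivative coordinates. Its coefficients give a nontrivial polynomial relation between \(p\) and \(F(p)\), so \(F\) is algebraic. The coefficients of its monic minimal polynomial are then rational first integrals. By (M1), \(F\) is algebraic over \(\C(H)\), a contradiction.
\end{proof}

\begin{proposition}[Minimality and irreducibility]\label{minimal}
Let \(X\) be maximal and let \(\xi\) be a generic motion. For every differential field \(\cL\supset\C\), taken with \(\xi\) in a common differential extension,
\[
\trdeg\bigl(\cL(\xi)/\cL\bigr)\in\{0,3\}.
\]
In particular, \(\xi\) is not reducible.
\end{proposition}

\begin{proof}
Call this degree \(d\). Since \(H(\xi)\in\C\), we have \(d\le3\). Suppose \(d\in\{1,2\}\). Let \(V\) be the smallest \(\cL\)-subvariety of \(\cO_c\) containing \(\xi\), and let \(j_k\) be its \(k\)-jet at \(\xi\). Explicitly, choose a transcendence basis \(z_1,\dots,z_d\) among the components of \(\xi\), and let \(D_i=\partial/\partial z_i\) be the corresponding \(\cL\)-derivations of \(\cL(\xi)\). The coordinates of \(j_k\) are the \(D\)-derivatives of \(\xi\) of order at most \(k\).

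Let \(\partial\) be the time derivation. The commutator \([\partial,D_i]\) vanishes on \(\cL\), so it equals \(-\sum_jD_i(\partial z_j)D_j\). Together with \(\partial\xi=X(\xi)\), this is the prolongation formula. Thus \(j_k\) is a solution of the lift of \(X\) to the bundle of \(k\)-jets of \(d\)-dimensional submanifolds of energy levels. The smallest \(\Bbbk\)-variety \(Z_k\) containing \(j_k\) is therefore, after extension of scalars to \(\C\), an invariant structure. It dominates \(\cO_c\), because \(\xi\) is generic. Also \(V\) is defined over a finitely generated extension \(\Bbbk'\) of \(\Bbbk\), and every \(j_k\) has coordinates in \(\Bbbk'(\xi)\). So \(\dim Z_k\) is bounded independently of \(k\).

Suppose first that \(T_\xi V\) is the line spanned by \(X\). Then the phase curve through the generic point of \(\cO_c\) is algebraic. The ratios of its Chow coordinates are rational first integrals that separate generic phase curves. This contradicts (M1).

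Otherwise take a generic complex point of \(Z_k\). It is the jet of a submanifold of \(\{h=0\}\), and we can choose the adapted chart so that \(dx\ne0\) on it. Coordinates on this submanifold are \(x\), or \((x,y)\), or \((x,t)\). So at least one of \(t,y\) is a dependent variable. For every polynomial \(f\) of degree at most \(k\) with \(f(0)=0\), the group \(S_k\) contains maps acting on \(\{h=0\}\) by
\[
t\mapsto t+f(x)\qquad\text{and by}\qquad y\mapsto y+f(x).
\]
They are generated, up to sign, by \(hf(x)\) and by a primitive of \(f\). The orbit of the jet thus has dimension at least \(k\). By (M2), \(\dim Z_k\ge k\), which is false for large \(k\). This proves that \(d\in\{0,3\}\).

The motion is not constant, so \(d=3\) over \(\C\). An extension of transcendence degree at most \(2\) lowers \(d\) by at most \(2\), so it keeps \(d=3\). Now let \(\cL'/\cL\) be strongly normal, with \(d=3\) over \(\cL\). In a universal extension choose an \(\cL\)-isomorphic copy \(\cL''\) of \(\cL'\) that is algebraically independent of \(\xi\) over \(\cL\). Then \(d=3\) over \(\cL''\). By the definition of strong normality, \(\cL'\) is contained in a field obtained from \(\cL''\) by adjoining finitely many constants. Adjoining them one at a time keeps \(d=3\), so \(d=3\) over \(\cL'\). Hence \(d=3\) over every field of an admissible tower.
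\end{proof}

\begin{remark}
Theorem~\ref{main} shows that there is no intermediate degree of solvability. One special integral near one point, or one reducible generic motion, already forces a global polynomial integral of degree at most four.
\end{remark}

\section{The Resonant Regimes}

Replacing \(M\) by \(\eps M\) and rescaling time turns the system on \(\cO_c\) into the system on \(\cO_{\eps c}\) with Hamiltonian
\[
H_\eps=H_0+\eps^2\,r\cdot\Gamma .
\]
The level \(H_\eps=E\) corresponds to \(H=E/\eps^2\). On a leaf \(\cO_{c'}\) we use the canonical Andoyer variables \((G,L;g,l)\) \cite{BM}. With \(\cos\vartheta=L/G\) and \(s=\sqrt{1-c'^2/G^2}\), they are given by
\begin{gather}
M=G\,\mathbf m,\qquad \Gamma=\frac{c'}{G}\,\mathbf m+s\,(\mathbf a\cos g+\mathbf b\sin g),\label{And}\\
\mathbf m=(\sin\vartheta\sin l,\ \sin\vartheta\cos l,\ \cos\vartheta),\qquad
\mathbf a=\partial_\vartheta\mathbf m,\qquad \mathbf b=(\cos l,\,-\sin l,\,0).\notag
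\end{gather}
These formulas remain valid for complex values with \(G\,s\sin\vartheta\ne0\). In these variables \(H_0\) does not depend on \(c'\), and \(H_\eps\) is holomorphic at \(\eps=0\). Let \((J,\theta)\) be action--angle variables of \(H_0\), and put \(\omega=\partial H_0/\partial J\).

\begin{definition}[Pendulum resonance]
A torus \(J=J^*\) is a \textbf{pendulum resonance} if, for a primitive vector \(n\in\Z^2\),
\[
H_0(J^*)\ne0,\qquad \omega(J^*)\ne0,\qquad n\cdot\omega(J^*)=0,\qquad H_0''(J^*)(n,n)\ne0,
\]
and if a symplectic change of variables, holomorphic near the torus and in \(\eps\) and equal to the identity at \(\eps=0\), gives
\begin{equation}\label{NF}
H_\eps=\bar H(J,\eps)+\eps^NU(J,n\cdot\theta)+O(\eps^{N+1}),\qquad U(J^*,\psi)=u\cos(\psi-\psi_0),
\end{equation}
with \(N\ge2\), \(u\ne0\) and \(\psi_0\in\R\). Its \textbf{central orbit} is the loop \(\{J=J^*,\ n\cdot\theta=\psi_0\}\), with \(\theta\) real.
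\end{definition}

\begin{theorem}[Infinitely Many Resonances]\label{res}
If \((I,r,c)\) is not classical, there are infinitely many pendulum resonances with \(G=1\).
\end{theorem}

\begin{proof}[Proof for a triaxial body]
Here \(r\neq0\). Number the axes so that \(I_2\) is the middle moment and either \(r_3\ne0\) or \(r=(0,r_2,0)\). Consider the real Euler motions on \(\cO_0\) with \(G=1\) for which \(M\) encircles the third axis:
\[
M=(a_1\operatorname{cn}\tau,\ a_2\operatorname{sn}\tau,\ a_3\operatorname{dn}\tau),\qquad a_1a_2a_3\ne0 .
\]
Here \(\tau\) is proportional to \(t\), and \(K,K'\) denote the usual complete elliptic integrals.

\emph{Step 1: the resonant tori.} Let \(\Delta(E)\) be the increment of \(g\) over \(0\le\tau\le2K\) at energy \(E\). We have \(\dot g=\sin^2l/I_1+\cos^2l/I_2>0\). As \(E\to E_*=1/(2I_2)\), this arc passes once by a nondegenerate saddle of the Euler equations. The standard expansion at a saddle gives
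\[
\Delta(E)=A(E)\log|E-E_*|+B(E),\qquad A,B\ \text{analytic},\quad A(E_*)\ne0 .
\]
Thus \(\Delta\to\infty\), and \(\Delta'\ne0\) near \(E_*\).

Take \(J_2=G\), so that \(\omega_2/\omega_1=\pm\Delta/\pi\). The tori with \(\Delta=\pi m\), for large integers \(m\), are resonant with \(n=(\mp m,1)\). The frequency ratio depends only on \(H_0/G^2\), so it has nonzero derivative along the level curve of \(H_0\). This says that \(H_0''(n,n)\ne0\).

The potential contains only the harmonics \(0,\pm1\) in \(\theta_2\). Its non-resonant divisors are therefore bounded away from zero near \(J^*\). One averaging step gives the first formula of \eqref{NF} with \(N=2\), and \(U(J^*,\cdot)\) is the mean of \(r\cdot\Gamma\) over the closed orbits of the torus in \(\cO_0\).

Along one of these orbits put
\[
\Gamma^\pm=\Gamma\mp iM\times\Gamma=e^{\mp ig}(\mathbf a\pm i\mathbf b).
\]
The other orbits are obtained by replacing \(\Gamma\) with \(\operatorname{Re}(e^{-i\psi}\Gamma^+)\), which shifts \(n\cdot\theta\) by \(\psi\). So \(U(J^*,\cdot)\) is a cosine with real phase. It remains to show that \(r\cdot\Gamma^+\) has nonzero mean.

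\emph{Step 2: the poles of \(\Gamma^+\).} The vectors \(M,\Gamma^+,\Gamma^-\) form a basis of solutions of \(\dot v=v\times\Omega\). They are eigenvectors of \(v\mapsto M\times v\), with eigenvalues \(0,i,-i\).

At a pole of \(M\) this linear equation has a regular singular point. Its residue matrix is skew-symmetric. It has the eigenvalue \(-1\), since the solution \(M\) has a simple pole, so its eigenvalues are \(-1,0,1\). The local monodromy is thus unipotent. It also preserves the three eigenlines, so it is trivial. Hence \(\Gamma^\pm\) are meromorphic in \(\tau\), with at most simple poles.

The frame \((M,\Gamma,M\times\Gamma)\) is orthonormal, so \(\Gamma^+_j\Gamma^-_j=1-M_j^2\). The right side has a double pole. Therefore every component \(\Gamma_j^+\) has a simple pole, with nonzero residue, at every pole of \(M\).

\emph{Step 3: the mean.} Let \(R_j\) be the rotation by \(\pi\) about the \(j\)-th axis. Then \(M(\tau+2K)=R_3M(\tau)\) and \(M(\tau+2iK')=R_2M(\tau)\). Consequently
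\[
\Gamma^+(\tau+2K)=e^{-i\Delta}R_3\Gamma^+(\tau),\qquad \Gamma^+(\tau+2iK')=\kappa R_2\Gamma^+(\tau)
\]
for a constant \(\kappa\). Suppose that \(\Gamma_j^+\) is \(2K\)-periodic. Integrate it around the rectangle with vertices \(\pm K\) and \(\pm K+2iK'\), which contains only the pole \(iK'\). This gives
\[
(1\pm\kappa)\int_{-K}^{K}\Gamma_j^+\,d\tau=2\pi i\operatorname{Res}_{iK'}\Gamma_j^+\ne0,
\]
so \(\Gamma_j^+\) has nonzero mean.

If \(r_3\ne0\), take \(m\) even. Then \(\Gamma_3^+\) is \(2K\)-periodic, while \(\Gamma_1^+,\Gamma_2^+\) are antiperiodic and have zero mean. If \(r=(0,r_2,0)\), take \(m\) odd, so that \(\Gamma_2^+\) is \(2K\)-periodic. In both cases \(u\ne0\).
\end{proof}

\begin{proof}[Proof for a symmetric body]
Normalise \(I_1=I_2=1\) and \(I_3=1/a\), and rotate the axes so that \(r=(0,r_2,r_3)\). Since the triple is not classical, \(a\ne1\) and \(r_2\ne0\). Now \(J=(G,L)\), \(\theta=(g,l)\) and
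\[
H_0=\tfrac12\bigl(G^2+(a-1)L^2\bigr).
\]
For the moment treat \(\mu=\eps^2\) and \(c'=\eps c\) as independent small parameters. Put \(\alpha=(1,1)\) and \(\beta=(1,-1)\). By \eqref{And}, \(r\cdot\Gamma=\sum_\gamma v_\gamma(J)e^{i\gamma\cdot\theta}\), where \(\gamma\in\{-1,0,1\}^2\), \(v_{-\gamma}=v_\gamma\), and
\begin{gather*}
v_\alpha=\frac{r_2s(G+L)}{4G},\qquad v_\beta=-\frac{r_2s(G-L)}{4G},\qquad v_{(0,0)}=\frac{r_3c'L}{G^2},\\
v_{(1,0)}=-\frac{r_3s\sqrt{G^2-L^2}}{2G},\qquad v_{(0,1)}=\frac{r_2c'\sqrt{G^2-L^2}}{2G^2}.
\end{gather*}
The non-classical triples fall into three cases. In each we take \(n=m\alpha+\delta\), with \(m\) large and even:
\[
\begin{array}{lll}
\text{(A)}& r_3\ne0,& \delta=(1,0);\\
\text{(B)}& r_3=0,\ a\notin\{2,4\},& \delta=\beta;\\
\text{(C)}& r_3=0,\ a=4,\ c\ne0,\quad& \delta=(0,1).
\end{array}
\]
The vector \(n=(n_1,n_2)\) is primitive. The resonant torus is
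\[
J^*=(1,L_m),\qquad L_m=-\frac{n_1}{(a-1)n_2}.
\]
The numbers \(L_m\) are distinct, so \(L_m\neq\pm1\) for large \(m\). If \(|L_m|>1\), the torus lies in the complex domain, which is allowed. Moreover
\[
H_0(J^*)\to\frac{a}{2(a-1)}\ne0,\qquad H_0''(n,n)\sim am^2,\qquad w:=\alpha\cdot\omega(J^*)=1-\frac{n_1}{n_2}\ne0 .
\]

\emph{Step 1: reduction to two harmonics.} Remove by Lie transforms all harmonics outside \(\Z n\), up to order \(\mu^{m+1}\). Only finitely many divisors occur, and the Hamiltonian stays even in \(\theta\). A harmonic of order \(\mu^j\) is a sum of \(j\) harmonics of the potential. One coordinate of \(n\) equals \(m+1\), so the result is
\[
\bar H(J,\mu,c')+2\mu^{m+1}u_m(J,c')\cos(n\cdot\theta)+O(\mu^{m+2}).
\]
In each case, \(m\alpha+\delta\) is the only way to write \(n\) as a sum of \(m+1\) harmonics present in the potential. So \(u_m\) can be computed from \(H^\alpha+\mu W\), to first order in \(W\), where
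\[
H^\alpha=H_0+\mu v_\alpha e^{i\alpha\cdot\theta},\qquad W=v_\delta e^{i\delta\cdot\theta}.
\]
Let \(\Phi\) be the normalising map for \(W=0\). The harmonics \(j\alpha\), \(j\geq1\), are non-resonant. Modulo \(\mu^{m+2}\), the terms of order zero and one in \(W\) therefore read
\[
H^\alpha\circ\Phi=H_0,\qquad \mu\,W\circ\Phi+\{H_0,\chi\}=\mu^{m+1}u_me^{in\cdot\theta}
\]
for some function \(\chi\). At \(J^*\) the bracket has no harmonic \(n\). Hence \(\mu^mu_m(J^*,c')\) is the coefficient of \(e^{in\cdot\theta}\) in \(W\circ\Phi(J^*,\theta)\).

The map \(\theta\mapsto\Phi(J^*,\theta)\) carries the linear flow to the flow of \(H^\alpha\). It differs from \((J^*,\theta)\) by a power series in \(\mu e^{i\alpha\cdot\theta}\) without constant term. These two properties determine it, because the coefficients are found recursively by dividing by multiples of \(w\).

\emph{Step 2: the flow of \(H^\alpha\).} Both \((\beta\cdot\nabla)\log v_\alpha\) and \((\alpha\cdot\nabla)\log v_\beta\) equal \(\partial_G\log(s/G)\). So near \(J^*\) there is a function \(S(J)\) with
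\[
e^{i\alpha\cdot\nabla S}=v_\alpha,\qquad e^{i\beta\cdot\nabla S}=v_\beta .
\]
In the canonical variables \((J,\tilde\theta)\), where \(\tilde\theta=\theta+\nabla S\), we have \(H^\alpha=H_0+\mu e^{i\alpha\cdot\tilde\theta}\). Now \((1,0)=(\alpha+\beta)/2\) and \((0,1)=(\alpha-\beta)/2\). Hence, up to nonzero constant factors,
\[
W=e^{i\delta\cdot\tilde\theta}\quad\text{in (A) and (B)},\qquad W=c'\,\frac{G-L}{G^2}\,e^{i\delta\cdot\tilde\theta}\quad\text{in (C)}.
\]
Write \(\langle\gamma,\gamma'\rangle=\gamma_1\gamma_1'+(a-1)\gamma_2\gamma_2'\), so that \(\langle\alpha,\alpha\rangle=a\). Put \(\phi=\phi_0+\omega(J^*)t\) and \(z=-a\mu e^{i\alpha\cdot\phi}/(2w^2)\). Direct substitution shows that
\[
J=J^*+\frac{2w}{a}\,\frac{z}{1-z}\,\alpha,\qquad
e^{i\gamma\cdot\tilde\theta}=e^{i\gamma\cdot\phi}\,(1-z)^{-2\langle\alpha,\gamma\rangle/a}\quad(\gamma\in\Z^2)
\]
solves \(\dot J=-i\mu\alpha e^{i\alpha\cdot\tilde\theta}\), \(\dot{\tilde\theta}=\omega(J)\). By uniqueness these formulas give \(\Phi(J^*,\cdot)\), up to the constant shift \(\nabla S(J^*)\) of its argument. So \(u_m(J^*,c')\) is the coefficient of \(z^m\) in \(e^{-i\delta\cdot\phi}W\), times a factor that is nonzero at \(c'=0\).

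\emph{Step 3: the coefficients.} Write \((q)_m=q(q+1)\cdots(q+m-1)\). In cases (A) and (B) the coefficients are, respectively,
\begin{equation}\label{AB}
\frac{(2/a)_m}{m!}\qquad\text{and}\qquad\frac{(4/a-2)_m}{m!}.
\end{equation}
The first is positive. Since \(4/a-2>-2\), the second vanishes only if \(a=2\) or \(a=4\). So \eqref{NF} holds with \(N=2m+2\) and \(\psi_0=0\).

In case (C), \(G-L\) is constant along the solution and \(w=1/(m+1)\). With \(\lambda=2/a\) and \(\rho=1-\lambda/(m+1)\), we get \(G=(1-\rho z)/(1-z)\). Also \(2\langle\alpha,\delta\rangle/a=2-\lambda\). Thus \(e^{-i\delta\cdot\phi}W\) is a nonzero multiple of \(c'(1-z)^\lambda(1-\rho z)^{-2}\). Since
\[
\frac{d}{dz}\,\frac{(1-z)^\lambda}{z^{m+1}}=-(m+1)\,\frac{(1-z)^{\lambda-1}(1-\rho z)}{z^{m+2}},
\]
integration by parts gives
\begin{equation}\label{CC}
\operatorname{Res}_0\frac{(1-z)^\lambda}{z^{m+1}(1-\rho z)^2}
=\frac{m+1}{\rho}\operatorname{Res}_0\frac{(1-z)^{\lambda-1}}{z^{m+2}}
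=\frac{(1-2/a)_{m+1}}{\rho\,m!}.
\end{equation}
This is nonzero for \(a=4\). The function \(u_m\) is divisible by \(c'=\eps c\), because \(v_\delta\) is, and the remainder is \(O(\eps^{2m+4})\). So \eqref{NF} holds with \(N=2m+3\) and \(\psi_0=0\).
\end{proof}

\begin{remark}
Formulas \eqref{AB} and \eqref{CC} account for the classical ratios. For an equatorial centre of mass, the coefficient \((4/a-2)_m\) vanishes for large \(m\) exactly at the ratios \(2:2:1\) and \(4:4:1\). The coefficient \(c\,(1-2/a)_{m+1}\) vanishes identically at \(2:2:1\), but at \(4:4:1\) only when \(c=0\).
\end{remark}

\section{Twist Orbits and Near-Integrable Dynamics}

\begin{proposition}[Birth of twist orbits]\label{birth}
The central orbit of a pendulum resonance is a limit of twist orbits of \(H_\eps\), along a sequence of nonzero values \(\eps\to0\).
\end{proposition}

\begin{proof}
Complete \(\psi=n\cdot\theta-\psi_0\) to a pair of angles \((\psi,\chi)\) by a unimodular change, with conjugate actions \((P,Q)\). At \(J^*\),
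\[
\partial_PH_0=0,\qquad \nu:=\partial_QH_0\ne0,\qquad \partial_P^2H_0=H_0''(n,n)\ne0 .
\]
Solve \(H_\eps=H_0(J^*)\) for \(Q\), and use \(\chi\) as time. By \eqref{NF} the reduced Hamiltonian is
\[
-Q=F_0(P,\eps)+\eps^NF_1(P,\psi)+O(\eps^{N+1}),\qquad F_1(P^*,\psi)=\frac u\nu\cos\psi .
\]
The function \(F_0(\cdot,\eps)\) has a nondegenerate critical point \(P(\eps)\) near \(P^*\). Put \(\eps=\zeta^2\), \(\eta=\zeta^N\) and \(P=P(\eps)+\eta q\). The equations become
\[
\frac{d(\psi,q)}{d\chi}=\eta\bigl(Y_0+O(\zeta)\bigr),\qquad Y_0=\frac1\nu\bigl(H_0''(n,n)\,q,\ u\sin\psi\bigr).
\]
The return map over \(0\le\chi\le2\pi\) is therefore \(\mathrm{id}+2\pi\eta Y_\zeta\), where \(Y_\zeta\) is holomorphic in \(\zeta\) and equals the pendulum field \(Y_0\) at \(\zeta=0\).

The origin is a nondegenerate zero of \(Y_0\), with eigenvalues \(\pm\kappa\ne0\). It continues to a zero of \(Y_\zeta\). This gives a closed orbit that tends to the central orbit, with multipliers
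\[
\Lambda^{\pm1}=1\pm2\pi\kappa\eta+o(\eta).
\]
Diagonalise the linear part of \(Y_\zeta\) holomorphically in \(\zeta\). The nonlinear terms of the return map carry the factor \(2\pi\eta\). The divisors used to reach \eqref{BNF} carry the same factor:
\[
\Lambda^{i-j}-\Lambda^{\pm1}=2\pi\eta\bigl((i-j\mp1)\kappa+o(1)\bigr).
\]
Hence the changes of variables that remove the non-resonant quadratic and cubic terms converge to those for the vector field \(Y_0\). So \(b/(2\pi\eta)\) converges to the resonant cubic coefficient of \(Y_0\). That coefficient is nonzero: \(Y_0\) rescales to the standard pendulum, whose frequency at amplitude \(A\) is \(1-A^2/16+\cdots\). Thus \(b\ne0\) for small \(\zeta\ne0\).

Finally, \(\Lambda\) is a nonconstant holomorphic function of \(\zeta\). Outside a countable set of \(\zeta\), it is not a root of unity and \(d\Lambda/d\zeta\ne0\). On \(\cO_c\) the orbit has energy \(H_0(J^*)\zeta^{-4}\), which is a local coordinate for \(\zeta\ne0\). So the multiplier has nonzero derivative with respect to the energy.
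\end{proof}

\begin{theorem}[Density of Twist Orbits]\label{dense}
If \((I,r,c)\) is not classical, the union of the twist orbits is Zariski dense in \(\cO_c\).
\end{theorem}

\begin{proof}
Suppose that a nonzero regular function \(f\) on \(\cO_c\) vanishes on all twist orbits. The function \(f(M+c\Gamma,\Gamma)\) is regular on \(\cO_0\). Let \(f_0\ne0\) be its homogeneous part of highest degree \(D\) in \(M\). If points \((M_\eps,\Gamma_\eps)\in\cO_{\eps c}\) tend to \((M,\Gamma)\in\cO_0\), then
\[
\eps^Df(M_\eps/\eps,\Gamma_\eps)\to f_0(M,\Gamma).
\]
By Proposition~\ref{birth}, \(f_0\) vanishes on the central orbits of all resonances in Theorem~\ref{res}. These lie in the irreducible threefold
\[
\Sigma=\cO_0\cap\{M\cdot M=1\}\cong SO(3,\C).
\]
By homogeneity, \(f_0\not\equiv0\) on \(\Sigma\). We derive a contradiction in each case.

\emph{Symmetric body.} On \(\Sigma\), the function \(f_0\) is a trigonometric polynomial in \((\vartheta,g,l)\). For large \(m\), no two of its harmonics in \((g,l)\) differ by a multiple of \(n\). They therefore remain linearly independent on the central orbit. So all their coefficients vanish at a value of \(\vartheta\) with \(\cos\vartheta=L_m\). The \(L_m\) are distinct, so the coefficients vanish identically and \(f_0\equiv0\).

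\emph{Triaxial body.} Rotation of \(\Gamma\) about \(M\) is a circle action on \(\Sigma\) that commutes with the Euler field \(X_0\). Write \(f_0=p_1+\dots+p_e\) as a sum of nonzero polynomials of distinct weights for this action. The Wronskian
\[
\mathcal W=\det\bigl(X_0^{\,i-1}p_j\bigr)_{i,j=1}^e
\]
is a polynomial of a single weight. It vanishes on each central orbit, since the \(p_j\) are linearly dependent there. Hence it vanishes on the whole resonant torus, which the circle action sweeps out from that orbit. These real two-dimensional tori lie in infinitely many different levels of \(H_0\), so \(\mathcal W\equiv0\) on \(\Sigma\).

Along every Euler trajectory the \(p_j\) therefore satisfy a nontrivial linear relation with constant coefficients. Each \(p_j\) vanishes identically on only finitely many tori, and \(\Delta\) is not constant. So we can choose a trajectory that is dense in a torus on which no \(p_j\) vanishes identically. The relation then holds on the whole torus, which is impossible for nonzero functions of distinct weights.
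\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Map of the Integrable Cases and Applications}

Consider the setting of \cite{Mit}, where \(r=(0,0,r_3)\), and let \(r_3\ne0\). In the plane of the ratios \((I_2/I_1,\,I_3/I_1)\), the equivalent conditions of Theorem~\ref{main} hold exactly on the following set:
\begin{itemize}
\item the Lagrange line \(I_2/I_1=1\), for every \(c\);
\item the Kovalevskaya points \((\frac12,1)\) and \((2,2)\), for every \(c\);
\item the Goryachev--Chaplygin points \((\frac14,1)\) and \((4,4)\), for \(c=0\) only.
\end{itemize}
Everywhere else the Galois groupoid is maximal.

This corrects Theorem~3.1 of \cite{Mit}. The tensors \(\operatorname{diag}(1,2,2)\) and \(\operatorname{diag}(2,3,3)\) both have the signature called orthogonally split there. With \(r\) on the third axis, the first is a Kovalevskaya top, while the second has a maximal groupoid on every leaf. Likewise the ratio \(2:2:1\), described in \cite{Mit} as non-integrable, is integrable when \(r\) is axial or equatorial, and maximal otherwise.

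The theorem also determines the \textbf{tensor invariants} of a non-classical top on a leaf. In the classical cases such invariants were studied by Tsiganov \cite{Tsiganov}.

\begin{proposition}[Tensor invariants]
Let \((I,r,c)\) be non-classical. In adapted frames, the components of a rational tensor field on \(\cO_c\) invariant under \(X\) belong to \(\C(H)\) and form an \(S_1\)-invariant tensor. In particular, the invariant rational vector fields, \(2\)-forms and bivectors are the multiples of \(X\), \(\sigma\) and \(\sigma^{-1}\) by elements of \(\C(H)\).
\end{proposition}

\begin{proof}
Apply (M2) to the closure of the graph of the tensor field. It shows that the components do not depend on the adapted frame. They are thus rational first integrals on \(\cO_c\), and (M1) applies.

The vectors fixed by \(SL_2\) are spanned by \(\partial_t\) and \(\partial_h\). The \(2\)-forms fixed by \(SL_2\) are spanned by \(dt\wedge dh\) and \(dx\wedge dy\). Invariance under the flow of \(hx\) leaves only the multiples of \(\partial_t\) and of \(\sigma\). Bivectors correspond to \(2\)-forms through \(\sigma\).
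\end{proof}

\section{Discussion and Outlook}

The four classical cases are the only ones in which the heavy top preserves an algebraic structure beyond those determined by its energy and symplectic form. In all other cases almost every motion is a transcendent of order three that cannot be reduced to lower order. The same resonance coefficients that prove this also single out the ratios \(2:2:1\) and \(4:4:1\) and the condition \(c=0\).

Three questions lie outside the result.
\begin{itemize}
\item \textbf{Individual energy levels.} The theorem holds for every area constant, but it concerns generic energies and generic motions. Solvable particular motions, such as those of Hess, do exist. We have not classified exceptional energy levels.
\item \textbf{Transcendental structures.} We exclude special integrals, however they branch. Ziglin excludes single-valued analytic integrals, however transcendental they are. Neither statement contains the other. A version of Theorem~\ref{main} for invariant structures with meromorphic coefficients would bring the two together.
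\item \textbf{Other systems.} Proposition~\ref{criterion} uses only that \(X\) is an algebraic Hamiltonian field with two degrees of freedom and irreducible generic energy levels. For the gyrostat and the Kirchhoff equations, the remaining task is to prove density of twist orbits.
\end{itemize}

\end{document}
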